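\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cum}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\PP}{\mathbb{P}}
\begin{document}
\title{Taylor Diffusion in Gaussian Turbulent Velocity Fields\\
with Smooth Time Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fluid particles in a homogeneous, incompressible Gaussian velocity field are
proved to diffuse, at any Kubo number and without molecular diffusivity, if
the Eulerian time correlations decay faster than every power and the
frequency spectrum has a Gaussian lower bound. All Lagrangian velocity
cumulants then decay faster than every power, the transport equation for the
Green's function has finite limiting coefficients at all orders, and the eddy
diffusivity is positive definite. The field may be analytic in time, so that
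its past determines its future, as in Kraichnan's 1970 model. The main tool
is a functional formula showing that the law of a chaotic trajectory is
stable under small changes of the field.
\end{abstract}

Taylor \cite{Taylor} reduced the spreading of marked fluid particles to the
correlation of their Lagrangian velocity, and Batchelor \cite{Batchelor}
described it by the Green's function $G(x,t)$, the distribution of the
displacement. Neither is given directly by the Eulerian statistics.
Approximate closures have a long history \cite{Corrsin,Roberts,Phythian}, and
a standard test for them is Kraichnan's Gaussian field with time correlation
$\exp(-\omega_0^2t^2/2)$ \cite{Kraichnan}. Pandya \cite{Pandya} proposed a
closed set of equations for Gaussian fields and described it as exact. The
exact Furutsu--Novikov flux, however, involves the random response of the
trajectory and is not closed (see, e.g., \cite{Bragg}), and we show below
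that the proposed set misses the fourth cumulant of the displacement. There
remains the question whether $G$ obeys a closed equation with finite
coefficients at large times.

Without molecular diffusivity or a small parameter, diffusive behavior has
been proved for fields that decorrelate exactly after a finite time
\cite{KP}, for Markovian fields with a spectral gap \cite{CX,FK}, and for
mixtures of Markovian Gaussian fields \cite{Chojecki}. Recently it was
extended to Markovian fields of small compressibility \cite{Kom26}. It is
expected that, for incompressible Gaussian fields, exponential decay of the
covariance alone is enough \cite{Chojecki}. All these proofs use the fresh
randomness that enters the field as time advances. Kraichnan's field is
analytic in time and has none, and we know of no proof that its eddy
diffusivity is even finite. In this letter we prove diffusion for a class of
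fields that contains it.

Let $u=U+u'$ be a real Gaussian field on $\mathbb R\times\mathbb R^d$,
$d\ge2$, stationary and homogeneous, with constant mean $U$ and covariance
\[
\av{u'(t,x)u'(0,0)^T}=\int e^{ik\cdot x}\,\Gamma(t,k)\,\mu(dk),\qquad
\Gamma(t,k)=\int e^{i\nu t}S(\nu,k)\,d\nu .
\]
Here $\mu$ is a finite even measure, $S$ is Hermitian and nonnegative, and
$|\Gamma|\le1$. Incompressibility means $S(\nu,k)k=0$. We assume:
\begin{itemize}
\item[(H1)] $\int(1+|k|)^5\mu(dk)<\infty$, and
$\iint(1+|k|)^4|\nu|^\alpha\,{\rm tr}\,S\,d\nu\,\mu(dk)<\infty$ for some
$\alpha\in(0,1)$.
\item[(H2)] For every $p$, one has
$|\Gamma|+|\partial_t\Gamma|+|\partial_t^2\Gamma|\le C_p|t|^{-p}$ for large
$|t|$, uniformly in $k$.
\item[(H3)] $S(\nu,k)\ge e^{-b\nu^2}q(k)$ for some $b>0$ and some Hermitian
$q(k)=\overline{q(-k)}\ge0$ such that $\int q\,d\mu$ is positive definite.
\end{itemize}
Let $\Pi_k$ be the projection on $k^\perp$. Examples are $\Gamma=f(t)\Pi_k$
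with $f=e^{-\omega_0^2t^2/2}$ ($\omega_0>0$), $1/\cosh t$ or $e^{-|t|}$, and
any isotropic $\mu\neq0$ with finite fifth moment. The mass of $\mu$, and
hence the Kubo number, is arbitrary. The fields of \cite{Chojecki} are also
included when they satisfy (H1) and their one-point covariance is
nondegenerate.

Let $\dot X=u(t,X)$, $X(0)=0$, and $V(t)=u(t,X(t))$. Expanding
$\partial_t\log\av{e^{ik\cdot X(t)}}$ in powers of $k$ gives
\begin{equation}
\frac{\partial G}{\partial t}=\sum_{j\ge1}D^{(j)}(t)\cdot(-\nabla)^jG,
\label{KM}
\end{equation}
where $j!\,D^{(j)}(t)$ is the time derivative of the $j$th cumulant tensor of
$X(t)$. Equation (\ref{KM}) is understood order by order in $k$. Joint
cumulants are denoted by $\cum{\ }$.

\medskip\noindent\textbf{Theorem.} {\it Assume (H1)--(H3).

(i) For all $j\ge2$ and all $p$,
\[
|\cum{V_{i_1}(s_1)\cdots V_{i_j}(s_j)}|\le
C_{j,p}\bigl(1+\max_{a,a'}|s_a-s_{a'}|\bigr)^{-p}.
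\]

(ii) $D^{(1)}=U$, and each $D^{(j)}(t)$ tends to a finite limit with error
$O(t^{-p})$ for every $p$. Taylor's eddy diffusivity
$D=D^{(2)}(\infty)=\frac12\int_{-\infty}^\infty\cum{V(t)V(0)^T}\,dt$ is
positive definite.

(iii) As $\epsilon\to0$, the process
$\epsilon[X(t/\epsilon^2)-Ut/\epsilon^2]$ converges in law, in
$C([0,\infty);\mathbb R^d)$, to Brownian motion with covariance $2D$. All its
moments converge as well.}
\medskip

The proof replaces $u$ by a field with finite memory $L$. We show that the
particle in that field forgets its past in a time polynomial in $L$, and that
the replacement does not affect Lagrangian statistics over such times. Both
facts come from the last of three formulas, which we discuss first.

\medskip
\textit{Functional Formulas:} Write $|w|_2=|w|+|\nabla w|+|\nabla^2w|$. Let
$w$ be a centered Gaussian field whose spatial derivatives of order at most
two have variances at most $B$, and increments of variance at most
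$B(|t-s|+|x-y|)^\alpha$. Dudley's bound and the Borell--TIS inequality
\cite{AT}, applied on unit cells, give for $n\ge1$
\begin{equation}
\PP\Bigl(\sup_{|t|,|x|\le n}|w|_2>y\Bigr)\le Cn^{d+1}e^{-cy^2/B}.\tag{F1}
\end{equation}
By (H1) this applies to $u'$. It also applies, with the same $B$, to any
centered independent summand of $w$. All fields below are incompressible,
$C^2$ in $x$, piecewise continuous in $t$ and, by F1, of at most linear
growth. They therefore generate global volume-preserving flows.

Next, let $\omega$ be a spatially homogeneous collection of random fields
which includes the velocity, and let $\tau_y$ be translation by $y$. The
classical identity of Lumley \cite{Lumley,Zirbel} for the trajectory through
the origin is
\begin{equation}
\av{f(\tau_{X(t)}\omega)}=\av{f(\omega)}.\tag{F2}
\end{equation}
In particular $V$ is stationary, and $V(t)$ has the Gaussian law of $u(0,0)$.

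The third formula needs some notation. Cutting $q$ off outside a large ball
preserves (H3), so we may assume that $Q(x)=\int e^{ik\cdot x}q(k)\mu(dk)$
has bounded derivatives of all orders. Its columns are divergence free, and
$Q(0)$ is invertible. Let $W_s(x)$ be a Wiener process in $s$ with spatial
covariance $Q$, and let $\xi_n$ be independent standard normal vectors,
independent of $W$. Let $\delta>0$ be a small constant, depending only on $d$
and $Q$. Given $\Lambda\ge1$, put $\Delta=1/\lceil\Lambda/\delta\rceil$,
divide time into steps $I_n=[n\Delta,(n+1)\Delta)$, and consider
\begin{equation}
v(t,x)=\sum_n\lambda_n\int_{I_n}\phi(t-s)\,dW_s(x)
+\sigma\sum_n\xi_n1_{I_n}(t)+v_1(t,x).\label{v}
\end{equation}
Here $0<\lambda_n\le1$, $\sigma\ge0$, the field $v_1$ is independent of
$(W,\xi)$, and $\phi$ is a Schwartz function with
\begin{equation}
\phi\ge0,\qquad\int\phi\le1,\qquad
\int_{|t|\le\delta\Delta}\phi\ge1-\delta.\label{phi}
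\end{equation}
Let $I\ni0$ be a union of $N$ consecutive steps, let $R\ge3\Lambda|I|+1$, and
put $\|w\|=\sup\{|w|_2:t\in I,\ |x|\le R\}$. For the trajectory of a field
$w$ that passes through the origin at time $0$, let ${\bf x}[w]$ be the list
of its positions at the end points of these steps, and $V[w]$ its velocity.

Declare each step of $I$ to be of one of two types. On a \emph{$W$-step} the
\emph{steering noise} consists of the increments of $W$ within the step, and
$\gamma_n=\lambda_n$. On a \emph{$\xi$-step}, allowed if $\sigma>0$, the
steering noise is $\xi_n$, and $\gamma_n=\sigma$. Let $\zeta$ be a random
element of a Polish space such that the steering noise is independent of
$\zeta$, $v_1$ and the remaining noise taken together. Let ${\cal E}$ be the
event that $\|v\|\le\Lambda$, that $|\xi_n|\le\Lambda$ on the $\xi$-steps,
and that $|W_{(n+1)\Delta}(y)-W_{n\Delta}(y)|\le\Lambda$ for $|y|\le R$ on
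the $W$-steps.

Finally, let $r$ be a deterministic field with $\|r\|\le\varepsilon$, and put
$\varepsilon_n=\varepsilon$. If $\phi$ vanishes outside $[-L/2,L/2]$, with
$L\ge2$, we may instead put $\varepsilon_n=\varepsilon4^{-d_n/L}$, where
$d_n$ is the distance from $I_n$ to the time support of $r$. Suppose that
\[
\kappa:=N\varepsilon+\Lambda\sum_{I_n\subset I}\varepsilon_n/\gamma_n\le\delta .
\]
Then, with $C$ depending only on $d$ and $Q$,
\begin{align}
\av{\Psi({\bf x}[v+r],\zeta)\,1_{\cal E}}&\le
e^{C\kappa}\av{\Psi({\bf x}[v],\zeta)},\tag{F3a}\\
|\av{F(V[v+r])}-\av{F(V[v])}|&\le C\kappa+\PP({\cal E}^c).\tag{F3b}
\end{align}
Here $\Psi\ge0$ is any measurable function. The functional $F$ depends on
the velocity at finitely many times in $I$, takes values in $[0,1]$, and is
$1$-Lipschitz for the maximum norm. The point of F3 is that the factor
$e^{\Lambda|I|}$, which governs the separation of trajectories, does not
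appear.

Cancelling a perturbation by a shift of the noise is a familiar device in
the ergodic theory of forced systems \cite{HM,KNS}. Here the shift acts both
forward and backward in time, so Girsanov's theorem is not available. We
treat the positions as independent unknowns, as in multiple shooting, and use
a finite-dimensional change of variables of Ramer's type \cite{Ramer}.

We now verify the formulas. For F2, let $\Phi$ be the flow map over $[0,t]$
and $g$ a probability density. By homogeneity and conservation of volume, the
left side equals
\[
\Bigl\langle\int g(x)f(\tau_{\Phi(x)}\omega)dx\Bigr\rangle
=\Bigl\langle\int g(\Phi^{-1}y)f(\tau_y\omega)dy\Bigr\rangle
=\Bigl\langle f(\omega)\int g(y+\Phi^{-1}0)dy\Bigr\rangle=\av{f(\omega)}.
\]

For F3, let ${\bf x}=(x_n)$ be any list of positions with $x_0=0$. Let
$y_n(t)$, $t\in I_n$, be the trajectory of $w$ starting from $x_n$. Define
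the mismatches and the piecewise velocity by
\[
z_n({\bf x},w)=\frac{y_n((n+1)\Delta)-x_{n+1}}{\Delta},\qquad
{\cal V}({\bf x},w)(t)=w(t,y_n(t)).
\]
The equations $z({\bf x},w)=z$ can be solved successively, outward from
$x_0$. Since volume is conserved, ${\bf x}\mapsto z({\bf x},w)$ is a
diffeomorphism of $\mathbb R^{dN}$ whose Jacobian has modulus $\Delta^{-dN}$.
We give $\mathbb R^{dN}$ the norm $|z|=\max_n|z_n|$. Let $g$ be a probability
density supported in $|z|\le1$. For bounded continuous $f$,
\begin{equation}
\Delta^{-dN}\int f({\bf x})\,g(z({\bf x},w))\,d{\bf x}\longrightarrow
f({\bf x}[w])\label{moll}
\end{equation}
boundedly as the support of $g$ shrinks to $0$. On ${\cal E}$, the condition
$g(z({\bf x},v+r))\ne0$ forces $|x_n|\le3\Lambda|I|\le R-1$ for all $n$. We
fix such an ${\bf x}$.

Put $Z_n=\lambda_n\Delta^{-1}[W_{(n+1)\Delta}(x_n)-W_{n\Delta}(x_n)]$ on a
$W$-step and $Z_n=\sigma\xi_n$ on a $\xi$-step. These Gaussian vectors are
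independent, with covariances $\lambda_n^2Q(0)/\Delta$ and $\sigma^2{\bf 1}$
respectively. Regression on $Z=(Z_n)$ gives $v=v^\perp+hZ$, where
$hZ=\sum_nh_nZ_n$ and, for the two types of step,
\[
h_n(t,x)=(\phi*1_{I_n})(t)\,Q(x-x_n)Q(0)^{-1},\qquad
h_n(t,x)=1_{I_n}(t)\,{\bf 1}.
\]
Note that $\|ha\|\le C|a|$. We condition on the residuals of the regression
and on all non-steering variables. This fixes $v^\perp$ and $\zeta$, and
leaves the Gaussian density $\pi$ of $Z$ unchanged.

The derivative $M(w)$ of $a\mapsto z({\bf x},w+ha)$ at $a=0$ has the blocks
\[
M_{nl}=\frac1\Delta\int_{I_n}J_n(t)\,h_l(t,y_n(t))\,dt,
\]
where $J_n(t)$ is the Jacobian matrix of the flow from $t$ to $(n+1)\Delta$.
Let $\|w\|\le2\Lambda$. Since $\Lambda\Delta\le\delta$, we have
$|y_n-x_n|\le2\delta$ and $|J_n-{\bf 1}|\le C\delta$. By (\ref{phi}), the mean
of $\phi*1_{I_n}$ over $I_n$ is at least $1-3\delta$. Hence the mean of
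$\sum_{l\ne n}\phi*1_{I_l}$ over $I_n$ is at most $3\delta$. Taking $\delta$
small, we obtain in operator norm
\begin{equation}
|M(w)-{\bf 1}|\le C\delta\le1/4.\label{diag}
\end{equation}
If also $\|w'\|\le2\Lambda$, Gronwall's inequality on a single step shows
that $y_n$ and $J_n$ change by at most $C\Delta\|w-w'\|$ when $w$ is replaced
by $w'$. Therefore
\begin{equation}
z({\bf x},w),\ {\cal V}({\bf x},w)\ \mbox{and}\ M(w)\ \mbox{change by at most }
C\|w-w'\|.\label{lip}
\end{equation}

Let $O$ be the open convex set of $Z$ for which $\|v\|<3\Lambda/2$. For
$Z\in O$, Eqs.~(\ref{diag}) and (\ref{lip}) show that
$a\mapsto a-z({\bf x},v+ha)+z({\bf x},v+r)$ is a contraction of a ball
$|a|\le C\varepsilon$. Its fixed point $a(Z)$ is $C^1$ in $Z$ and solves
\begin{equation}
z({\bf x},v+ha)=z({\bf x},v+r).\label{steer}
\end{equation}
Equivalently, $\bar Ma=z({\bf x},v+r)-z({\bf x},v)$, where
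$\bar M=\int_0^1M(v+sha)\,ds$. The right side vanishes on the steps where $r$
does. If $\phi$ is supported in $[-L/2,L/2]$, then $\bar M$ connects only
steps at distance at most $L/2$. The $j$th term of the Neumann series for $a$
then vanishes on step $n$ unless $j\ge d_n/L$. So for either choice of
$\varepsilon_n$ we have $|a_n|\le C\varepsilon_n$.

Consider the map $\Theta(Z)=Z+a(Z)$. The right side of (\ref{steer}) is an
injective function of $Z\in O$, by (\ref{diag}) and convexity, so $\Theta$ is
injective. Its derivative $M(v+ha)^{-1}M(v+r)$ is within $C\varepsilon$ of
the identity. Its Jacobian is thus at least
$(1-C\varepsilon)^{dN}\ge e^{-C'\kappa}$. On ${\cal E}$, moreover,
\[
\log\frac{\pi(Z)}{\pi(\Theta(Z))}\le
C\sum_n\Bigl(\frac{\Lambda|a_n|}{\gamma_n}+\frac{|a_n|^2}{\gamma_n^2}\Bigr)
\le C'\kappa .
\]
For every $H\ge0$ it follows that
\[
\int1_{\cal E}\,H(\Theta(Z))\,\pi(Z)\,dZ\le e^{C\kappa}\int H(Z)\,\pi(Z)\,dZ.
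\]

Take $H=\Psi({\bf x},\zeta)\,g(z({\bf x},v))$, with $\Psi$ bounded and
continuous. Use (\ref{steer}) on the left, remove the conditioning, integrate
over ${\bf x}$, and apply (\ref{moll}). This gives F3a for such $\Psi$. It is
then an inequality between two finite measures, and holds for all measurable
$\Psi\ge0$. Next take
$H=[F({\cal V}({\bf x},v))+C\varepsilon]\,g(z({\bf x},v))$. With (\ref{lip}),
the same steps give
$\av{F(V[v+r])1_{\cal E}}\le e^{C\kappa}[\av{F(V[v])}+C\varepsilon]$.
Applying this to $F$ and to $1-F$ proves F3b.

\medskip
\textit{Eulerian Analysis:} We first put $u$ in the form (\ref{v}). Fix a
Schwartz function $\phi_1\ge0$ of integral one whose Fourier transform is
supported in $[-1,1]$. Given $\Lambda$, put
\begin{equation}
\Omega=C_0\Lambda,\qquad\phi(t)=\Omega\,\phi_1(\Omega t),\qquad
\lambda=e^{-b\Omega^2/2}.\label{band}
\end{equation}
We choose $C_0\ge1$, depending only on $\delta$ and $\phi_1$, so that
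(\ref{phi}) holds. The field $\lambda\int\phi(t-s)dW_s$ has spectral density
$\lambda^2|\hat\phi(\nu)|^2q(k)/2\pi$, which is at most $S/2\pi$ by (H3).
Hence $u$ is, in law, the sum of this field and an independent one. If
$\Lambda$ is of order $\sqrt{\log L}$, then $\lambda$ is only polynomially
small in $L$. This is the reason for the Gaussian lower bound in (H3).

Now let $L$ be a large even integer, and put
\[
\Lambda=A\sqrt{\log L},\qquad\sigma=L^{-\beta},\qquad m=\lceil\log^2L\rceil.
\]
The constant $A$, and an exponent $K$ below, will not depend on $\beta\ge1$.
All estimates are asserted for $L$ large depending on $\beta$.

Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on
$[-1/4,1/4]$ and supported in $[-1/2,1/2]$. Let $\rho$ be the autocorrelation
of $e^{-t}1_{[0,1]}(t)$. It vanishes for $|t|\ge1$, and its spectral density
$\hat\rho$ lies between two positive multiples of $(1+\nu^2)^{-1}$. Define
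\[
\tilde\Gamma(t,k)=\chi(t/L)\,\Gamma(t,k)+\sigma^2\rho(t)\,\Pi_k .
\]
The time Fourier transform of $[1-\chi(t/L)]\Gamma$ is Hermitian and
annihilates $k$. By (H2) it is $o(\sigma^2)(1+\nu^2)^{-1}$. The spectral
density $\tilde S$ of $\tilde\Gamma$ therefore satisfies
\begin{equation}
\tfrac12\sigma^2\hat\rho\,\Pi_k\le\tilde S-S\le2\sigma^2\hat\rho\,\Pi_k .
\label{S}
\end{equation}
So $\tilde\Gamma$ is the covariance of $\tilde u=u+r_1$, where $r_1$ is a
centered Gaussian field, independent of $u$, which obeys F1 with
$B=C\sigma^2$.

The truncated kernel $\tilde\phi(t)=\chi(t/L)\phi(t)$ still satisfies
(\ref{phi}). Its Fourier transform differs from $\hat\phi$ by
$o(\sigma)(1+|\nu|)^{-1}$. Also $q\le C\Pi_k$, by integrating (H3) over
$\nu$. Hence
\[
\frac{\lambda^2}{2\pi}|\hat{\tilde\phi}|^2q\le
\frac{\lambda^2}{\pi}|\hat\phi|^2q+\frac1\pi|\hat{\tilde\phi}-\hat\phi|^2q
\le\tilde S .
\]
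In law, then, $\tilde u=U+\lambda\int\tilde\phi(t-s)dW_s+u_1$. Here $u_1$ is
a centered stationary Gaussian field, independent of $W$, whose covariance
vanishes for $|t|\ge L$.

We split $u_1$ by Wold's method. Let ${\cal H}_t$ be the closed linear span
of the components of $u_1(s,x)$, $s\le t$. Let $P_j$ be the projection on
${\cal H}_{jL}\ominus{\cal H}_{(j-1)L}$. Since $u_1(t,x)$ lies in
${\cal H}_t$ and is orthogonal to ${\cal H}_{t-L}$, we have
$u_1=\sum_jP_ju_1$, and $P_ju_1$ vanishes for $|t-jL|\ge L$. The $P_j$
commute with spatial translations.

Let the \emph{block} $\omega_j$ consist of $P_ju_1$ and the increments of $W$
in $|s-jL|\le L/2$, with time measured from $jL$. The blocks are independent,
identically distributed, Gaussian and spatially homogeneous. The contribution
$w_j$ of $\omega_j$ to $\tilde u$ vanishes for $|t-jL|\ge L$. Our
finite-memory field is
\[
\tilde v=U+\sum_jw_j+\sigma\sum_n\xi_n1_{I_n}(t).
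\]
Let $\tilde X$ be its trajectory through the origin at time $0$, with
velocity $\tilde V$, and put $\eta_j=\tau_{\tilde X(jL)}\omega_j$.

The motion for $t<0$ uses only $\omega_j$, $j\le0$, and $\xi_n$, $n<0$. The
motion for $t\ge0$ uses only $\omega_j$, $j\ge0$, and $\xi_n$, $n\ge0$. Given
$\eta_0=\omega_0$, the past of the trajectory together with $(\eta_j)_{j<0}$
is thus independent of its future together with $(\eta_j)_{j>0}$. By F2 the
same holds at every time $jL$, with positions measured from $\tilde X(jL)$.
In particular, $\eta_j$ is a stationary Markov chain. A related block
construction is used in \cite{KP}. What we need in addition is a mixing time
that is polynomial in $L$.

Define the seminorm $|\omega_j|_*$ as the supremum of $|w_j|_2$ over all $t$
and $|x|\le L^2$, plus the largest modulus, for $|x|\le L^2$, of an increment
of $W$ over one step of the block. Let ${\cal G}$ be the set of blocks with
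$|\omega|_*\le\Lambda/100$. By F1 we can fix $A$, independently of $\beta$,
so that
\begin{equation}
\PP(\omega_j\notin{\cal G})\le L^{-10},\qquad
\PP(|\xi_n|>\Lambda)\le L^{-10},\label{good}
\end{equation}
and so that the first bound still holds with radius $2L^2$ in place of $L^2$.
Fix an integer $K\ge7+bC_0^2A^2$.

\medskip\noindent\textbf{Lemma.} {\it Let $F_\pm$ be a square-integrable
function of $(\tilde X(\pm mL),\eta_{\pm m})$. Put
$\bar F_\pm(\omega_0)=\av{F_\pm|\omega_0}$ and
${\cal D}=\av{(F_+-F_-)^2}$, and let $c$ be the mean of $\bar F_+$ given
$\omega_0\in{\cal G}$. Then}
\begin{equation}
\av{(\bar F_+-c)^2\,1_{\cal G}(\omega_0)}\le L^K{\cal D}.\label{gap}
\end{equation}

To prove it, note that conditional independence gives
\begin{equation}
{\cal D}=\av{(F_--\bar F_-)^2}+\av{(\bar F_--\bar F_+)^2}
+\av{(F_+-\bar F_+)^2}.\label{pyth}
\end{equation}
Let $\omega'$ be an independent copy of $\omega_0$. As in the Maurey--Pisier
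argument \cite{Pisier}, put
$\omega(\theta)=\omega_0\cos\theta+\omega'\sin\theta$. We take
$\theta=\pi/(2n_0)$ with $n_0=\lceil L^3/\lambda\rceil$. Let $F_+^\theta$ be
$F_+$ computed with $\omega(\theta)$ in place of $\omega_0$. Let ${\cal A}$
be the event $|\omega_0|_*,|\omega'|_*\le\Lambda/50$. Let ${\cal B}$ be the
event that $\omega_j\in{\cal G}$ for $0<|j|\le m$, and that
$|\xi_n|\le\Lambda$ on all steps of $I=[-mL,mL)$. It is independent of
$(\omega_0,\omega')$, and $\PP({\cal B})\ge1/2$. We claim that
\begin{equation}
\av{(F_+^\theta-F_-)^2\,1_{{\cal A}\cap{\cal B}}}\le2{\cal D}.\label{claim}
\end{equation}

Indeed, $\hat\omega=\omega(\theta/2)$ and
$\check\omega=\omega(\theta/2+\pi/2)$ are independent copies of $\omega_0$,
and
\[
\omega_0=\hat\omega\cos\tfrac\theta2-\check\omega\sin\tfrac\theta2,\qquad
\omega(\theta)=\hat\omega\cos\tfrac\theta2+\check\omega\sin\tfrac\theta2 .
\]
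Condition on $\check\omega$, with $|\check\omega|_*\le\Lambda$; this bound
holds on ${\cal A}$. Then $\tilde v$ has the form (\ref{v}) with kernel
$\tilde\phi$ and $\lambda_n\ge\lambda/2$, where $W$ is taken from
$\hat\omega$ in the central block. The pair $(F_-,F_+)$ is computed from the
trajectory of $\tilde v$. The pair $(F_-,F_+^\theta)$ is computed from that
of $\tilde v+r$, where $r=2\sin(\theta/2)\,\check w\,1_{t\ge0}$ and
$\check w$ is the field of $\check\omega$. This $r$ is supported in
$0\le t\le L$, and $\|r\|\le\varepsilon:=\theta\Lambda$ for $R=L^2$.

Let the steps within distance $L$ of the ends of $I$ be $\xi$-steps, and all
others $W$-steps. Then $\zeta=(\omega_{-m},\omega_m)$ is admissible in F3,
and ${\cal A}\cap{\cal B}\subset{\cal E}$. We have $N\le L^2$, and
$d_n\ge(m-2)L$ on the $\xi$-steps. Since $4^{-m}/\sigma\to0$,
\[
\kappa\le CL^2\Lambda^2\theta\,\bigl(\lambda^{-1}+4^{-m}\sigma^{-1}\bigr)
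\le C'\Lambda^2/L\longrightarrow0 .
\]
Now $(F_+-F_-)^2$ is a function of $({\bf x}[\tilde v],\zeta)$. Applying F3a
and averaging over $\check\omega$ gives (\ref{claim}).

Write $\bar F_+(\omega(\theta))-\bar F_-(\omega_0)$ as the sum of
$\bar F_+(\omega(\theta))-F_+^\theta$, $F_+^\theta-F_-$ and
$F_--\bar F_-(\omega_0)$. Square it and average over ${\cal A}\cap{\cal B}$.
By (\ref{pyth}), (\ref{claim}) and the independence of ${\cal B}$,
\[
\av{[\bar F_+(\omega(\theta))-\bar F_-(\omega_0)]^2\,1_{\cal A}}\le18{\cal D}.
\]
The middle term of (\ref{pyth}) then gives
\[
\av{[\bar F_+(\omega(\theta))-\bar F_+(\omega_0)]^2\,1_{\cal A}}\le38{\cal D}.
\]
Each rotated pair $(\omega(i\theta),\omega(i\theta+\pi/2))$ has the law of
$(\omega_0,\omega')$. It satisfies the condition defining ${\cal A}$ whenever
$\omega_0,\omega'\in{\cal G}$. The triangle inequality over
$i=0,\dots,n_0-1$ thus yields
\[
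\av{[\bar F_+(\omega')-\bar F_+(\omega_0)]^2\,1_{\cal G}(\omega_0)
1_{\cal G}(\omega')}\le38n_0^2{\cal D}\le L^K{\cal D}.
\]
The left side is $2\PP({\cal G})\ge1$ times the left side of (\ref{gap}).
This proves the Lemma.

We next deduce that the chain mixes. First,
\begin{equation}
\PP(\eta_m\in{\cal G}\,|\,\eta_0)\ge1/2\quad\mbox{outside an event of
probability }4e^{-L}.\label{return}
\end{equation}
To see this, note that $\eta_m\in{\cal G}$ if $|\tilde X(mL)|\le L^2$ and
$\omega_m$ satisfies the bound defining ${\cal G}$ on the ball of radius
$2L^2$. The second condition is independent of $\eta_0$ and fails with
probability at most $L^{-10}$. The first can fail only if $|\tilde v|>L/m$
somewhere in $[0,mL]\times\{|x|\le L^2\}$, which has probability at most
$e^{-L}$ by F1. Markov's inequality gives (\ref{return}).

Let ${\cal P}$ be the $2m$-step transition operator of the chain, and let $f$
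be bounded with mean zero. Apply the Lemma to $F_+=f(\eta_m)$ and
$F_-=({\cal P}f)(\eta_{-m})$, for which
${\cal D}=\|f\|_2^2-\|{\cal P}f\|_2^2$. By (\ref{pyth}),
$\av{(F_--\bar F_+)^2}\le{\cal D}$, and so
$\av{(F_--c)^21_{\cal G}(\eta_0)}\le4L^K{\cal D}$. Since
$|c|\le\|f\|_\infty$, Eq.~(\ref{return}) and stationarity give
\[
\|{\cal P}f\|_2^2\le\av{(F_--c)^2}\le
8L^K\bigl(\|f\|_2^2-\|{\cal P}f\|_2^2\bigr)+16e^{-L}\|f\|_\infty^2 .
\]
By iteration,
$\|{\cal P}^nf\|_2^2\le(e^{-n/(9L^K)}+16e^{-L})\|f\|_\infty^2$. Take
$n=L^{K+1}$, which corresponds to a time $2mL^{K+2}\le L^{K+3}-L$. If $F_1$
depends on $\tilde V$ at times up to $s$, and $F_2$ on $\tilde V$ at times
from $s+L^{K+3}$ on, the Markov property yields
\begin{equation}
|\av{F_1F_2}-\av{F_1}\av{F_2}|\le Ce^{-L/18}\,\|F_1\|_\infty\|F_2\|_\infty .
\label{mix}
\end{equation}

It remains to compare $\tilde V$ with $V$. Fix $p$, and put $T=L^{K+4}$,
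$I=[0,T)$ and $R=T^2$. We apply F3b to $u$ itself, decomposed by
(\ref{band}) with a new level $\Lambda'=A'\sqrt{\log L}$ and the
corresponding step length and amplitude $\lambda'$. All steps are $W$-steps.
By F1, $\PP({\cal E}^c)\le L^{-p}$ if $A'$ is large in terms of $p$ and $K$.

In law, $\tilde v=u+r$, where $r=r_1+\sigma\sum_n\xi_n1_{I_n}$ is independent
of $u$. By F1, $\|r\|\le\sigma L$ outside an event of probability $e^{-L}$.
Conditionally on such an $r$,
\[
\kappa\le C\Lambda'^2\,TL\sigma/\lambda'
=C\Lambda'^2L^{K+5+bC_0^2A'^2/2-\beta}.
\]
We now choose $\beta$ so large that $\kappa\le L^{-p}$. There is no
circularity, because $K$ and $A'$ do not depend on $\beta$. Thus
$|\av{F(V)}-\av{F(\tilde V)}|\le CL^{-p}$ for every $F$ allowed in F3b.

By F2, $V(t)$ and $\tilde V(t)$ are Gaussian with bounded means and
variances. Clipping their components to $[-L,L]$ therefore changes any moment
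of fixed order by $O(e^{-L})$. A product of $j$ clipped components is bounded
by $L^j$ and has Lipschitz constant at most $jL^{j-1}$. Hence, for all
$s_1,\dots,s_j\in[0,T)$,
\begin{equation}
\bigl|\av{V_{i_1}(s_1)\cdots V_{i_j}(s_j)}
-\av{\tilde V_{i_1}(s_1)\cdots\tilde V_{i_j}(s_j)}\bigr|\le CL^{j-p}.
\label{stab}
\end{equation}

\medskip
\textit{Lagrangian Statistics:} We can now prove the Theorem. For (i),
stationarity lets us assume $0=s_1\le\dots\le s_j=s$. The cumulants are
bounded, so we may take $s$ large. Two consecutive times differ by at least
$s/j$. Let $L$ be the largest even integer with $L^{K+3}\le s/j$; then $s<T$.
By (\ref{stab}), and by (\ref{mix}) after clipping, every moment formed from
the $j$ variables factorizes across this gap up to an error $CL^{j-p}$. The
cumulant is a polynomial in these moments, and it vanishes when they
factorize exactly. It is therefore $O(L^{j-p})$. Since $L\asymp s^{1/(K+3)}$
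and $K$ does not depend on $p$, part (i) follows.

By F2, $D^{(1)}=\av{V}=U$. For $j\ge2$, stationarity shows that $D^{(j)}(t)$
is the symmetric part of
\[
\frac1{(j-1)!}\int_{[-t,0]^{j-1}}
\cum{V(0)\otimes V(s_2)\otimes\cdots\otimes V(s_j)}\,ds_2\cdots ds_j .
\]
Part (i) gives the convergence asserted in (ii). It also shows that the joint
cumulants of order $j\ge3$ of the rescaled process in (iii) are
$O(\epsilon^{j-2})$, while the covariance tends to $2D\min(s,t)$. Hence the
moments and the finite-dimensional laws converge. Finally, (i) gives
$\av{|X(t)-X(s)-U(t-s)|^4}\le C|t-s|^2$, and Kolmogorov's criterion gives
tightness. This proves (iii).

To prove that $D$ is positive definite, suppose that $e\cdot De=0$ for a unit
vector $e$. The variance $\Sigma(t)$ of $e\cdot X(t)$ has derivative
$2e\cdot D^{(2)}(t)e=O(t^{-2})$, so it tends to a finite limit
$\Sigma_\infty$. We have
$\Sigma(s)^{1/2}\le\Sigma(t+s)^{1/2}+\Sigma(t)^{1/2}$, and $\Sigma(s)>0$ for
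small $s>0$ by (H3). Hence $\Sigma_\infty>0$.

Put $Y_j=e\cdot[\tilde X(jL)-UjL]$ and $J=L^{K+3}$. By (\ref{stab}) with $p$
large, $\av{Y_j^2}=\Sigma(jL)+o(1)$ uniformly for $0\le j\le J$. Let
${\cal M}_j$ be the conditional mean of $Y_J$ given $\eta_i$ and
$\tilde X(iL)$ for $0\le i\le j$. This martingale is bounded in $L^2$,
uniformly in $L$. By the Markov property, ${\cal M}_j=Y_j+f_j(\eta_j)$ for
some functions $f_j$. Its increments are orthogonal, so there is a
$j\in[m,J-m-1]$ with
\[
\av{({\cal M}_{j+m+1}-{\cal M}_{j-m})^2}\le Cm/J\le L^{-K-2}.
\]
For $i=j$ and $i=j+1$, apply the Lemma, centered at time $iL$, to
$F_\pm={\cal M}_{i\pm m}-Y_i$. Here $\bar F_+=f_i(\eta_i)$. We obtain
constants $c_i$ such that
$\av{(f_i(\eta_i)-c_i)^21_{\cal G}(\eta_i)}\le L^{-2}$. On the event
$\eta_j,\eta_{j+1}\in{\cal G}$, the increment
\[
Y_{j+1}-Y_j={\cal M}_{j+1}-{\cal M}_j-f_{j+1}(\eta_{j+1})+f_j(\eta_j)
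\]
is therefore within $3/L$ of a constant in $L^2$. The complement of this
event has probability at most $2L^{-10}$, and the $L^4$ norm of the increment
is $O(L)$. Writing its variance as half the mean square difference of two
independent copies, we find that this variance is $O(L^{-2})$. By
stationarity it also equals $\av{Y_1^2}=\Sigma(L)+o(1)$, which tends to
$\Sigma_\infty>0$. This contradiction completes the proof of the Theorem.

Lastly we compare Eq.~(\ref{KM}) with the closure of \cite{Pandya}. In that
closure the two coefficient tensors are computed from backward trajectories
issued from $(x,t)$, so in a homogeneous field they do not depend on $x$. The
closure thus makes $G$ Gaussian and $D^{(j)}(t)=0$ for $j\ge3$.

Take Kraichnan's field with $U=0$ and a smooth, non-constant spatial
covariance invariant under rotations and reflections. In law,
$X_1(t)=tV_1(0)+t^3\ddot V_1(0)/24+O(t^5)$, with the error in $L^4$. Since
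$V_1(0)$ is Gaussian, an integration by parts using stationarity gives
\[
\cum{X_1(t)^4}=\frac{t^6}6\cum{V_1V_1V_1\ddot V_1}+O(t^8)
=-\frac{t^6}2\,{\rm Cov}(V_1^2,\dot V_1^2)+O(t^8).
\]
Here $\dot V_1=\partial_tu_1+u\cdot\nabla u_1$, with subscripts denoting
components. At one point, $u$, $\partial_tu$ and $\nabla u$ are independent.
Hence
\[
\cum{X_1(t)^4}=-t^6\av{u_1^2}^2\av{(\partial_1u_1)^2}+O(t^8),
\]
which is negative for small $t>0$. A second-order equation with coefficients
independent of $x$ cannot, therefore, be exact. The Theorem shows that such
an equation does govern the diffusive scaling limit, and that the correction
at each higher order has a finite coefficient.

\medskip
\textit{Concluding Remarks:} We have shown that Taylor's picture of turbulent
self-diffusion holds for incompressible Gaussian fields under conditions on
the Eulerian spectrum alone. The Lagrangian velocity decorrelates at every
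order, the coefficients of Eq.~(\ref{KM}) become constant, and the eddy
diffusivity is finite and nondegenerate. No Markov property, finite range of
dependence or small Kubo number is needed, and the field may be perfectly
predictable in time. Under (H1)--(H3) this confirms the expectation recorded
in \cite{Chojecki}, with decay faster than every power in place of
exponential decay. We do not obtain a closed formula for $D$, and we do not
claim that the series in Eq.~(\ref{KM}) converges. Condition (H3) excludes
band-limited fields and spectra that vanish at some frequency for all $k$,
among them some of the finite-range fields of \cite{KP}. Compressible and
inhomogeneous fields are not covered, because the Lemma rests on F2.

\end{document}
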